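\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\Lin}{\Lambda_{\rm in}}
\newcommand{\Lex}{\Lambda_{\rm ex}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Closed nodal surfaces in hyperbolic space]{Payne's nodal conjecture fails for convex domains in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Payne conjectured that the nodal set of a second Dirichlet eigenfunction reaches the boundary, and Yau asked how far this extends to higher dimensions and to manifolds. The conjecture was recently proved for all bounded convex domains in $\R^n$. We show that it is false for convex domains in $\HH^3$. There is an open set of counterexamples, which contains polyhedra and smooth strictly convex domains. The proof combines a spectral estimate for a drift Laplacian, a nonlocal maximum principle, and the approximation of solutions on an unbounded convex domain by second eigenfunctions of bounded ones.
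\end{abstract}

\maketitle

\section{Introduction}
The nodal conjecture was stated by Payne \cite{Pay} in 1967. Let $\lambda_1<\lambda_2\leq\cdots$ be the Dirichlet eigenvalues of a bounded domain $\Omega$, with eigenfunctions $u_1,u_2,\dots$. By Courant's theorem, the sets $\{u_2>0\}$ and $\{u_2<0\}$ are connected. The conjecture asserts that
\begin{equation}\label{payne}
\overline{\{x\in\Omega\mid u_2(x)=0\}}\cap\pa\Omega\neq\emptyset .
\end{equation}
Melas \cite{Mel} and Alessandrini \cite{Ale} proved \eqref{payne} for convex planar domains, and Yau \cite[Problem 45]{Yau} asked whether it persists in higher dimensions and on manifolds with boundary. Sun \cite{Sun} has recently established it for every bounded convex domain in $\R^n$. Our main result is that this theorem does not extend to constant negative curvature.

\begin{theorem}\label{thm1}
For arbitrarily large $R$ there is a bounded, geodesically convex domain $\Omega\subset\HH^3$, containing a closed ball $\overline B_R$, such that $\lambda_2(\Omega)$ is simple and, after a choice of sign,
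$$u_2>0\quad\text{on }\Omega\setminus B_R.$$
In particular, the nodal set of $u_2$ and one of its nodal domains are compactly contained in $\Omega$.
\end{theorem}

The conclusion is stable, so it does not depend on the regularity of the boundary.

\begin{cor}\label{cor1}
Among the bounded convex domains in $\HH^3$, those which violate \eqref{payne} contain a nonempty open set for the Hausdorff distance. They include compact convex polyhedra and smooth strictly convex domains.
\end{cor}

The examples consist of a large ball, joined by thin sheets and tubes to a chain of distant rooms. The rooms fix the eigenvalue near
$$\lambda=1+\frac{\pi^2}{(R-a)^2},$$
for which the radial solution changes sign at radius $R-a$. Convexity forces every passage to leave the ball through a funnel of definite size, and this restricts $a$ from both sides. The funnels lower the first nonradial eigenvalue of the ball, and we can keep it above $\lambda$ when $a<\log 2$. The positive part of $u_2$ must also spread from each funnel to the next, and we can guarantee this when $a>2/\pi$. The construction succeeds because
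$$\frac2\pi<\frac23<\log2 .$$
These numbers are particular to dimension three. We make no claim about other dimensions or about horoconvex domains.

We now compare with earlier work. Before \cite{Sun}, the positive results for convex domains in higher dimensions required thinness or symmetry; see \cite{Dam} and the account in \cite{Ken}. A proof for all simply connected planar domains appears in the preprint \cite{SC}. The first Euclidean counterexample is due to M.~and T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN}. Fournais \cite{Fou} extended it to higher dimensions, Kennedy \cite{Ken} obtained examples homeomorphic to a ball for $n\geq3$, and Freitas and Leylekian \cite{FL} found a planar example with one hole. None of these domains is convex. Lin and Ni \cite{LN} produced closed nodal sets by adding a potential, and Freitas \cite{Fre} did so on surfaces of revolution. In Theorem~\ref{thm1} the domain is convex, the curvature is constant, and there is no potential.

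The idea of feeding a ball from an outer region through many openings comes from \cite{HHN,Fou}. There the openings can be made arbitrarily small and dense, which convexity forbids. That convex hyperbolic domains can have narrow necks was exploited in \cite{BCN} to make the gap $\lambda_2-\lambda_1$ small. The gap of order $R^{-3}$ in which we place $\lambda$ has been studied for large balls and horoconvex domains in \cite{NSW,Park}. Following the approach of Lu and Rowlett \cite{LR} to the gap, we regard the quotient of two solutions as a solution for a drift Laplacian, and we use their correspondence between weights and domains of higher dimension to obtain a Poincar\'e inequality.

The paper is arranged as follows. In \S2 we introduce the drift Laplacian and study its quadratic form on a ball. In \S3 we construct an unbounded convex domain, the core, and show that it has only one eigenvalue below $\lambda$. The maximum principle is proved in \S4 and used in \S5 to find a solution on the core which is positive on $\pa B_R$. In \S6 we attach the rooms and prove Theorem~\ref{thm1} and Corollary~\ref{cor1}.

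\section{Variational principles on a large ball}
Fix $o\in\HH^3$ and polar coordinates $(r,\omega)\in(0,\infty)\times\Sp$. We identify $\Sp$ with the sphere at infinity, and write $\theta$ for the colatitude and $\beta$ for the longitude of $\omega$. For a large integer $N$, put
$$h=\frac{\pi}{2N},\qquad \tanh R=\cos h,\qquad k=\frac{\pi}{R-2/3},\qquad\lambda=1+k^2,\qquad y=e^{R-r}.$$
Thus $e^{-R}=\tan(h/2)$. Let $B_R$ be centered at $o$, and let $S=\pa B_R$, which we identify with $\Sp$. The half-space bounded at infinity by an open disc is disjoint from $\overline B_R$ exactly when the disc has radius at most $h$.

A function $u$ satisfies $(\Delta+\lambda)u=0$ if and only if $G=u\sinh r$ satisfies
$$\cL G:=G_{rr}+\frac{\Delta_\omega G}{\sinh^2r}+k^2G=0 .$$
Here $\cL=\Delta_\phi+k^2$, where $\Delta_\phi=\Delta-\n\phi\cdot\n$ is the drift Laplacian for $\phi=2\log\sinh r$. Its measure is $d\nu=dr\,d\omega$, and for $u\in H^1_0$,
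$$\int(|\n u|^2-\lambda u^2)\,d\vol=Q(G):=\int(|\n G|^2-k^2G^2)\,d\nu .$$
We work with $G$, and write $G\in H^1_0$ when $u\in H_0^1$. The words \emph{solution}, \emph{subsolution} and \emph{supersolution} refer to $\cL$.

Until \S6, limits and the symbol $o(1)$ refer to $N\to\infty$. Positive constants $c,C$ are independent of $N$. The norm $\|\cdot\|_2$ is that of $L^2(\Sp)$.

On spherical harmonics of degree $l$, the operator $-\cL$ becomes
$$-\frac{d^2}{dr^2}+\frac{l(l+1)}{\sinh^2r}-k^2.$$
Let $f_l$ be the solution regular at $0$ with $f_l(R)=1$, let $\kappa_l=f_l'(R)$, and let $\mathcal G_l$ be the Dirichlet Green function on $(0,R)$. The Dirichlet-to-Neumann operator $\Lin$ of the ball acts on degree $l$ by $\kappa_l$.

\begin{lemma}\label{ball}
For large $N$, the form $Q$ on $H^1_0(B_R)$ is nondegenerate and has index one. Moreover:
\begin{enumerate}
\item $\kappa_0\to3/2$, $\kappa_1\to-3$, and $\kappa_l\geq\kappa_1$ for $l\geq1$.
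\item Given $\varepsilon>0$, there is $l_0$, independent of $N$, such that $\kappa_l\geq-\varepsilon$ for $l\geq l_0$ and large $N$.
\item For all $l$, $|f_l(r)|\leq C\min(1+r,1+R-r)$, and
$$|\mathcal G_l(r,r')|\leq C(1+r)(R-r')\quad\text{for }r\leq R/2\leq r'.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Up to normalization, $f_0=\sin kr$ and $f_1=\coth r\sin kr-k\cos kr$. We have $kR=\pi+2k/3$. Hence the first function has exactly one zero in $(0,R]$, which is interior. The second is positive on $(0,R]$, with value $k(1/3+o(1))$ and derivative $-k(1+o(1))$ at $R$. For $l\geq2$, Sturm comparison gives $0<f_l\leq f_1$, $0\leq\mathcal G_l\leq\mathcal G_1$ and $\kappa_l\geq\kappa_1$. This proves the assertion about the index, (1), and the first bound in (3).

For $l=0,1$ and $r\leq r'$, we have $\mathcal G_l(r,r')=f_l(r)\tilde f_l(r')$, where $\tilde f_l$ is the solution with $\tilde f_l(R)=0$ and $\tilde f_l'(R)=-1$. On $(R/2,R)$ the potential is $O(R^{-2})$, so $|\tilde f_l(r')|\leq C(R-r')$. This completes (3).

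For (2), fix $r_1>2$ and suppose $l(l+1)\geq2\sinh^2r_1$. Then the energy of $f_l$ on $(0,r_1)$ is at least $\int_0^{r_1}(f_l'^2+f_l^2)\geq f_l(r_1)^2$, so $f_l'/f_l\geq1$ at $r_1$. Comparison with $\sin k(r-r_1+1)$ on $(r_1,R)$ yields
$$\kappa_l\geq k\cot k(R-r_1+1)\longrightarrow-\frac1{r_1-5/3}.$$
Take $r_1$ large.
\end{proof}

\section{The convex core: a coarse estimate}\label{sec3}
Let $\ell=R^2$ and $T=R^3$. Let $\mathfrak m$ be the half meridian $\{\beta=0\}$, poles included, and let $Z$ be its closed $10Th$-neighborhood in $\Sp$. Then $|Z|\leq CTh$.

Let $\Gamma^*$ be the union of those circles $\theta=(2i-1)h$, $i\in\Z$, which lie in $\{Th\leq\theta\leq\pi-Th\}$. Delete the points within $10h$ of $\mathfrak m$, and join consecutive arcs by U-turns, alternately on the two sides of $\mathfrak m$. In units of $h$, the circles are nearly straight and at distance $2$ from each other, and we take the turns to be nearly semicircles. We obtain a simple $C^{1,1}$ arc $\Gamma$ of length at most $C/h$. It agrees with $\Gamma^*$ outside the $20h$-neighborhood of $\mathfrak m$, and
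\begin{equation}\label{reach}
\begin{split}
&\text{each point of $\Gamma$ is the point of tangency of two disjoint}\\
&\text{open discs of radius $h/2$ which do not meet $\Gamma$.}
\end{split}
\end{equation}

Choose $\alpha\in[e^{-\ell}h,2e^{-\ell}h]$ with $2\pi/\alpha\in\Z$. Mark points $\xi_1,\dots,\xi_M$ in order along $\Gamma$ as follows. On the circular arcs take the points with $\beta\in\alpha\Z$. On the turns insert points so that the distance from each $\xi_j$ to its neighbors is comparable to
$$d_j:=\alpha\sin\theta(\xi_j).$$
Then $M\leq N^3e^\ell$.

Let $K_0$ be the convex hull in $\HH^3$ of $\overline B_R$ and the ideal points $\xi_j$. For a small $\delta>0$, fixed below, the \emph{core} $K$ is the open $\delta$-neighborhood of $K_0$. It is convex and contains $B_{R+\delta}$. Put
$$E=K\setminus\overline B_R.$$
We define $K^*$ and $E^*$ in the same way from the points of $\Gamma^*$ with $\beta\in\alpha\Z$. They are invariant under rotation by $\alpha$, and everything in this section applies to them as well.

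The complement of $K_0$ is the union of the open half-spaces over discs of radius at most $h$ which contain no $\xi_j$. Consequently $K$ and $K^*$ agree over the points at distance more than $Th$ from $\mathfrak m$.

\begin{lemma}\label{geom}
The following hold, with constants independent of $\delta\in(0,1/10)$.
\begin{enumerate}
\item If $(r,\omega)\in K$ and $r\geq R+2$, then $|\omega-\xi_j|\leq Ce^{-r}$ for some $j$.
\item If $r(q)\geq R+4$, then $\vol(K\cap B(q,1))\leq C(\delta+y(q))$.
\item Let $\omega_N=(\theta_N,\beta_N)\notin Z$. Use the coordinates $y$, $z=(\beta-\beta_N)\sin\theta_N/h$, and $x=\theta/h$ minus the even integer nearest to $\theta_N/h$. Then the metric converges to $(dx^2+dy^2+dz^2)/y^2$, and $K$ converges locally to the $\delta$-neighborhood $K_\infty$ of
$$\{y>0\mid (x-2j)^2+y^2\geq1\text{ for all }j\in\Z\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The half-space over the disc of radius $3e^{-r}$ centered at $\omega$ contains $(r,\omega)$. This gives (1) for $K_0$, and hence for $K$.

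For (2) we may assume that $B(q,1)$ meets $K$. Choose $\xi_j$ as in (1), and place it at the origin of an upper half-space model, with the discs of \eqref{reach} of radius about $1/2$ and tangent to $\{x=0\}$. Since $K_0$ avoids the half-spaces over these discs, $|x|\leq C(x^2+y^2+z^2)$ on $K_0$. On $B(q,2)$ all three coordinates are $O(y(q))$. Thus $K_0\cap B(q,2)$ lies within hyperbolic distance $Cy(q)$ of the plane $\{x=0\}$.

In (3), we have $h\sinh r\to1/y$, and the marked points become dense in the lines $\{x\in2\Z+1\}$. The half-spaces over the discs which avoid these lines fill out the half-cylinders $(x-2j)^2+y^2<1$.
\end{proof}

Write $K_\infty=\{-\log y<\rho_\delta(x)\}$. As $\delta\to0$, the mean $\bar\rho$ of $\rho_\delta$ over a period decreases to
\begin{equation}\label{log2}
-\frac12\int_0^1\log(1-x^2)\,dx=1-\log2<\frac13 .
\end{equation}
We fix $\delta$ so small that $\bar\rho<1/3$ and the following two conditions hold. First, the $\delta$-tube about a geodesic has Dirichlet spectrum in $(2,\infty)$. Second, let $G\geq0$ be a subsolution of $\Delta_\phi+1$ or of $\Delta+2$ on $B(q,1)\subset\{r>1\}$, whose support has volume at most a fixed absolute multiple of $\delta$. Then we require
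\begin{equation}\label{mean}
G(q)\leq e^{-5}\sup_{B(q,1)}G.
\end{equation}
This is possible by the mean value inequality $G(q)\leq C\int_{B(q,1)}G$. By Lemma~\ref{geom}(2), there is a constant $L\geq5$ such that \eqref{mean} applies to functions supported in $\overline K$ whenever $r(q)\geq R+L-1$. From now on, constants may depend on $\delta$.

The $\delta$-neighborhood of a convex set satisfies uniform interior and exterior ball conditions. We therefore have the usual gradient and compactness estimates up to $\pa E$, uniformly in $N$; see \cite{GT}. We also have the boundary Harnack inequality:
\begin{equation}\label{harnack}
\begin{split}
&\text{if $G>0$ is a solution on $E$ which vanishes on $\pa E$, then}\\
&\text{$G/\dist(\cdot,\pa E)$ varies by a bounded factor on sets of bounded diameter.}
\end{split}
\end{equation}
We shall use its local form as well. By \emph{lateral distance} we mean distance in $\Sp$ divided by $h$.

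\begin{lemma}\label{decay}
Let $U\subset E$ be open. Let $G\in C(\overline U)$ be a subsolution which is bounded above. Suppose that $G\leq1$ on a closed set $\Sigma\subset\pa U$ and $G\leq0$ on $\pa U\setminus\Sigma$. If $\Sigma=\emptyset$, then $G\leq0$. In general,
$$G(q)\leq Ce^{-cd}\quad\text{and}\quad G(q)\leq Ce^{-5d'},$$
where $d$ is the lateral distance from $q$ to $\Sigma$, and $d'=\dist(r(q),r(\Sigma))$. The same holds on $E_\infty=K_\infty\cap\{y<1\}$ for the limit operator $y^2(\pa_x^2+\pa_z^2)+(y\pa_y)^2$.
\end{lemma}

\begin{proof}
There is $\gamma<1$ such that every $q\in E$ has a neighborhood $U_q$, of bounded lateral and radial size, with the following property. If $G'\geq0$ is a subsolution on $U_q$ which vanishes outside $E$, then $G'(q)\leq\gamma\sup_{U_q}G'$. Indeed, if $r(q)\geq R+L-1$, take $U_q=B(q,1)$ and use \eqref{mean}. Otherwise take
$$U_q=\{R<r<R+L,\ |\omega-\omega(q)|<4Lh\}$$
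and compare with
$$1-\frac{(R+L-r)^2}{L^2}+\frac{|\omega-\omega(q)|^2}{(4Lh)^2}.$$
This is a supersolution for large $N$, since $h\sinh r\geq1/2$. It is nonnegative on $S$, at least $1$ on the rest of $\pa U_q$, and at most $1-L^{-2}$ at $q$. The comparison is valid because $U_q$ carries the positive solution $\cos k(r-r(q))$.

Apply this to $(G-2\cos k(r-r(q)))_+$, extended by zero outside $U$. We obtain $\sup G\leq2/(1-\gamma)$. If $U_q$ does not meet $\Sigma$, we may apply it to $G_+$ instead. Iterating until we approach $\Sigma$ gives the first two assertions. For the last bound, note that all but a bounded part of the radial distance $d'$ must be covered by steps of length at most $1$ to which \eqref{mean} applies. The proof on $E_\infty$ is the same.
\end{proof}

Cover $\{r\geq R\}$ by boxes of bounded size and bounded overlap, in each of which a definite portion lies outside $K$. This is possible by Lemma~\ref{geom}(2). The Poincar\'e and trace inequalities on these boxes give
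\begin{equation}\label{coercive}
\int_EG^2\,d\nu+\|G|_S\|_2^2\leq C\int_E|\n G|^2\,d\nu\qquad\text{if }G=0\text{ on }\pa K.
\end{equation}
Since $k\to0$, the form $Q$ is coercive on $E$. Thus each smooth $g$ on $S$ has an extension $G_g$ to $E$ which is a solution of finite energy vanishing on $\pa K$. By exhaustion and Lemma~\ref{decay}, it is the unique bounded such solution. Put
$$\Lex g=-\pa_rG_g|_S,\qquad\Lambda=\Lin+\Lex .$$

\begin{prop}\label{gap}
For large $N$, $\langle\Lambda g,g\rangle\geq c\|g\|_2^2$. In particular, $Q$ has index one on $H^1_0(K)$.
\end{prop}

\begin{proof}
Write $K=\{r<R+\rho(\omega)\}$. By Lemma~\ref{geom}(1),
$$\rho(\omega)\leq C+\log_+\big(h/\dist(\omega,\Gamma)\big),$$
so $\rho$ is bounded in $L^2(\Sp)$. By Lemma~\ref{geom}(3) and $|Z|\to0$, it converges weakly to the constant $\bar\rho$.

Let $g'$ be the projection of $g$ to the harmonics of degree less than a fixed $l_0$, and let $D=\int_E|\n G_g|^2\,d\nu$. Integrating along rays and using the Cauchy--Schwarz inequality,
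$$D\geq\int\frac{g^2}{\rho}\geq\frac2{\bar\rho}\int gg'-\frac1{\bar\rho^2}\int\rho\,g'^2=\Big(\frac1{\bar\rho}-o(1)\Big)\|g'\|_2^2 .$$
By \eqref{coercive}, we also have $D\geq c_1\|g\|_2^2$ and $\langle\Lex g,g\rangle=(1-o(1))D$. Choose $t>0$ with $(1-t)/\bar\rho>3$, and choose $l_0$ by Lemma~\ref{ball}(2) with $\varepsilon=tc_1/2$. Then
$$\langle\Lambda g,g\rangle\geq\Big(\frac{1-t}{\bar\rho}-3-o(1)\Big)\|g'\|_2^2+\Big(\frac{tc_1}2-o(1)\Big)\|g\|_2^2 .$$
Finally, $H_0^1(K)$ is the $Q$-orthogonal sum of $H^1_0(B_R)$, $H^1_0(E)$, and the functions which are solutions on both sides of $S$. The indices of $Q$ on these spaces are $1$, $0$ and $0$.
\end{proof}

\section{A nonlocal maximum principle}
The operator $\Lambda^{-1}$ is positive definite, but there is no reason for it to preserve positive functions. We show that it does so in the limit for periodic data.

Let $g(x)$ be smooth and $2$-periodic, with mean $\bar g$. Let $F$ be the bounded solution of
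$$F_{xx}+F_{yy}+\frac1yF_y=0\quad\text{for }y>1,\qquad F(x,1)=g(x).$$
Its nonconstant Fourier modes are modified Bessel functions of order zero in the variable $\pi|j|y$. Hence $F-\bar g$ and its derivatives are $O(e^{-\pi y})$. Let $G$ be the bounded solution on $E_\infty$ which equals $g$ on $\{y=1\}$ and vanishes on $\pa K_\infty$. Define
$$\Lambda_\infty g=\frac32\,\bar g-F_y(\cdot,1)+G_y(\cdot,1).$$
The first term is the contribution of $\kappa_0$.

\begin{prop}[Maximum principle]\label{mp}
If $p>0$ is smooth and $2$-periodic, then $\Lambda_\infty g=p$ has a unique smooth $2$-periodic solution, and $g>0$. If $p$ is even, so is $g$.
\end{prop}

\begin{proof}
Suppose that $\min g=g(x_0)=-\mu\leq0$. The function $W=\sqrt y\,(F+\mu)$ is nonnegative and satisfies
$$W_{xx}+W_{yy}=-\frac{W}{4y^2}\leq0.$$
It therefore dominates the Poisson integral of $g+\mu$ in the half-plane $\{y>1\}$. The $2$-periodic Poisson kernel, normalized to have mean one, has minimum $\tanh\frac\pi2(y-1)$. Thus
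$$W(x,y)\geq(\bar g+\mu)\tanh\frac{\pi(y-1)}2 .$$
Both sides vanish at $(x_0,1)$, so $F_y(x_0,1)\geq\frac\pi2(\bar g+\mu)$. By Lemma~\ref{decay}, $G\geq-\mu$, so $G_y(x_0,1)\leq0$. Altogether,
\begin{equation}\label{pi2}
\Lambda_\infty g(x_0)\leq-\Big(\frac\pi2-\frac32\Big)(\bar g+\mu)-\frac32\,\mu\leq-\frac32\,\mu .
\end{equation}
Applied to $\pm g$, this shows that $\Lambda_\infty$ is injective. It is an elliptic operator of order one on the circle, with principal symbol $2|\xi|$, so it has index zero and is invertible. If $p>0$, then \eqref{pi2} excludes a nonpositive minimum of $g$. Evenness follows from uniqueness.
\end{proof}

To transfer this to $K$, we need to control errors uniformly in $N$. Let $\delta_S$ be the measure on $S$ given by $d\omega$.

\begin{lemma}\label{super}
There are a constant $r_0>2$ and a positive $H^1$ function $X$ on $K^+=K\setminus\overline B_{r_0}$, vanishing on $\pa K$, such that
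$$-\cL X\geq\delta_S+y^{-1}\mathbf 1_{\{r<R\}},\qquad X|_{r=r_0}\geq\frac12,\qquad X\leq C(1+\log y)\ \text{ for }r\leq R.$$
Consequently, the weak maximum principle for $\cL$ holds on $K^+$.
\end{lemma}

\begin{proof}
By Lemma~\ref{decay}, the extension $G_1$ of the constant $1$ is at most $1/2$ on $\{r=R+L_1\}$, for a constant $L_1$. Comparison with a radial solution on $\{R<r<R+L_1\}$ gives $\Lex1\geq c_2>0$. Put
$$X=\frac{\sin k(r-r_0+1)}{k}-e^{r-R}\quad\text{for }r_0\leq r\leq R,\qquad X=X(R)\,G_1\quad\text{on }E.$$
For $r<R$ we have $-\cL X\geq1/y$. Also $X(R)\to r_0-8/3$ and $X_r(R-)\to-2$. The coefficient of $\delta_S$ in $-\cL X$ is therefore at least $c_2(r_0-3)-3$, which exceeds $1$ if $r_0$ is large. The remaining bounds are immediate.

For $G\in H^1_0(K^+)$, Picone's inequality gives $Q(G)\geq\int G^2(-\cL X)/X$. Together with \eqref{coercive}, this shows that $Q(G)>0$ unless $G=0$. The maximum principle follows by testing with negative parts.
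\end{proof}

\begin{lemma}\label{apriori}
Let $Y\in H^1_0(K)$ satisfy $-\cL Y=e\,\delta_S+b$, where $e$ and $b$ are bounded and $b$ is supported in $\{R/2\leq r\leq R\}$. Put $b^*(\omega)=\sup_ry|b(r,\omega)|$. Then
$$\sup_{r=r_0}|Y|\leq C(\|e\|_2+\|b^*\|_2).$$
Moreover, $\|\Lambda^{-1}e\|_\infty\leq C\|e\|_\infty$.
\end{lemma}

\begin{proof}
Let $g=Y|_S$, and let the subscript $l$ denote the component of degree $l$. Then
$$(\Lambda g)_l=e_l+\int_0^Rf_l\,b_l\,dr,\qquad Y_l(r)=f_l(r)g_l+\int_0^R\mathcal G_l(r,r')b_l(r')\,dr' .$$
We have $\|b(r,\cdot)\|_2\leq e^{r-R}\|b^*\|_2$. By Lemma~\ref{ball}(3) and Proposition~\ref{gap}, both $\|g\|_2$ and $\|Y(r,\cdot)\|_2$, for $r\leq r_0+1$, are at most $C(\|e\|_2+\|b^*\|_2)$. Interior estimates give the first assertion. If $b=0$, Lemma~\ref{super} now gives $|Y|\leq C\|e\|_\infty X$ on $K^+$, which implies the second.
\end{proof}

\section{Solutions with sources at infinity}\label{sec5}
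Put $r_j=\log(C_1/d_j)$, where $C_1$ is a large constant. By Lemma~\ref{geom}(1), the component $E_j$ of $K\cap\{r>r_j\}$ which contains the ray to $\xi_j$ stays within a bounded distance of that ray. These \emph{ends} are disjoint, their complement in $K$ is bounded, and
$$R+\ell\leq r_j\leq2R+\ell+C.$$
For a solution $P$ on $E$ which vanishes on $\pa E$, we call $\pa_rP|_S$ its \emph{flux}.

\begin{lemma}\label{martin}
For each $j$ there is a unique positive solution $P_j$ on $E$ which vanishes on $\pa E$, is bounded outside $E_j$, and has flux $p_j$ with $\int p_j\,d\omega=h^2$. The $P_j$ are linearly independent. Every nonnegative solution vanishing on $\pa E$ is a nonnegative combination of them.
\end{lemma}

\begin{proof}
Solve on $E\cap B_t$ with nonnegative data supported on the cross-section $E_j\cap\{r=t\}$, normalize the flux, and let $t\to\infty$. By \eqref{harnack} and Lemma~\ref{decay}, a subsequence converges to a solution with the required properties. It is unbounded by Lemma~\ref{decay}, which gives linear independence.

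Let $P,P'$ be two positive solutions vanishing on $\pa E$ and bounded outside $E_j$. By \eqref{harnack}, the ratio $P/P'$ varies by a bounded factor on each cross-section of $E_j$. By Lemma~\ref{decay}, the same bounds hold everywhere before that cross-section. Hence $t_0:=\inf_EP/P'>0$. If $P-t_0P'$ were not zero, the same argument would give $\inf_E(P-t_0P')/P'>0$, which is impossible.

For the last assertion, split the given solution on $E\cap B_t$ according to its values on the $M$ cross-sections, and let $t\to\infty$.
\end{proof}

The uniqueness argument uses only Lemma~\ref{decay} and the comparability of two solutions on cross-sections. It therefore applies in two further settings. One is the part of $E$ lying over a disc of lateral radius $T$ about $\xi_j$. The other is the class of $z$-independent solutions on $E_\infty$, with an end replaced by the channel which descends to one of the lines $\{x\in2\Z+1\}$.

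Call a quantity \emph{negligible} if it is $O(e^{-cT})$. This property survives multiplication by $e^{C\ell}$, $N^C$ or $M$.

\begin{lemma}\label{flux}
We have $p_j\leq C$, and $p_j$ is negligible at lateral distance at least $T/2$ from $\xi_j$. The function
$$p^0=\sum_j\frac{d_j}h\,p_j$$
satisfies $0\leq p^0\leq CT^2$. There is a smooth, positive, even, $2$-periodic function $p_\infty$ such that $p^0=p_\infty(\theta/h)+o(1)$ uniformly on $\Sp\setminus Z$.
\end{lemma}

\begin{proof}
By \eqref{harnack}, $p_j$ varies by a bounded factor on discs of radius $h$, so $p_j\leq C$. Applying \eqref{harnack} along the ray to $\xi_j$ gives $P_j\leq e^{C\ell}$ on the first cross-section of $E_j$. By Lemma~\ref{decay}, $P_j$ and $p_j$ are negligible at lateral distance at least $T/2$ from $\xi_j$. The bound for $p^0$ follows.

Suppose that $\xi_j$ has lateral distance at least $5T$ from $\mathfrak m$. Let $P_j^*$ be the corresponding solution on $E^*$. The domains $E$ and $E^*$ have the same part $U$ over the disc of lateral radius $T$ about $\xi_j$. Subtract from $P_j$ and $P^*_j$ the bounded solutions on $U$ with the same boundary values. These corrections are negligible, and by uniqueness the remainders are proportional. Comparing the integrals of their fluxes over the disc of lateral radius $T/2$, we see that the factor differs from $1$ by a negligible amount. Hence $p_j-p_j^*$ is negligible, and it suffices to prove the last assertion for $E^*$.

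Let $\Phi_i$ be the sum of $(d_j/h)P_j^*$ over the marked points of the $i$-th circle, $\theta=\theta_i$. It is invariant under rotation by $\alpha$, and its flux has integral $2\pi h\sin\theta_i$. This is $h^2$ times the lateral length of the circle. By invariance and \eqref{harnack}, $\Phi_i$ is bounded over that circle as long as $r-R$ is bounded. We may therefore apply Lemma~\ref{decay} outside the channel
$$E^*\cap\{r\geq R+L_2,\ |\theta-\theta_i|\leq h/2\},$$
where $L_2$ is a large constant. It shows that $\Phi_i$, outside this channel, and its flux are at most $Ce^{-c|\theta-\theta_i|/h}$.

Now take $\omega_N\notin Z$, and use the coordinates of Lemma~\ref{geom}(3). Consider the circle corresponding to a given odd integer $x_i$. Any limit of $\Phi_i$ is a nonnegative $z$-independent solution on $E_\infty$ which vanishes on $\pa E_\infty$ and is bounded outside one channel. By the exponential bound, its flux has integral $1$ with respect to $dx$. By uniqueness, this flux is $\psi(x-x_i)$ for one fixed smooth even function $\psi$, which is positive by Hopf's lemma. The exponential bound allows us to sum over $i$, and we take $p_\infty(x)=\sum_{i\in\Z}\psi(x-2i-1)$.
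\end{proof}

We have little control over $Z$, so we strengthen the sources there. Define
\begin{equation}\label{weights}
m_j=\frac{d_j}h\big(1+N^{1/4}\mathbf 1_Z(\xi_j)\big),\qquad\Psi=\sum_jm_jP_j,\qquad p=\sum_jm_jp_j=p^0+p^1.
\end{equation}

\begin{prop}\label{positive}
For large $N$, $\Lambda^{-1}p\geq c>0$ on $S$.
\end{prop}

\begin{proof}
Let $V\in H^1_0(K)$ solve $-\cL V=p\,\delta_S$, so that $V|_S=\Lambda^{-1}p$. Let $g>0$ solve $\Lambda_\infty g=p_\infty$, and let $F$ be its extension to $\{y>1\}$. Since $g$ is even and $\pi/h$ is an even integer, $g_N=g(\theta/h)$ is smooth on $\Sp$. Its derivatives in units of $h$ are bounded, also at the poles. Define
$$A=\bar gf_0(r)+\chi(r)\big(F(\theta/h,y)-\bar g\big)\quad\text{on }B_R,\qquad A=G_{g_N}\quad\text{on }E.$$
Here $\chi$ is a cutoff which vanishes for $r\leq R/2$ and equals $1$ for $r\geq R/2+1$.

Let $b=\cL A$ on $B_R$, and $b=0$ elsewhere. Where $\chi=1$,
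$$b=\Big(\frac1{h^2\sinh^2r}-y^2\Big)F_{xx}+\frac{\cot\theta}{h\sinh^2r}F_x+k^2(F-\bar g).$$
Since $F_x$ vanishes at even integers, we obtain
\begin{equation}\label{berror}
y|b|\leq Ce^{-y}\Big(o(1)+\min\Big(1,\frac h{\sin\theta}\Big)\Big).
\end{equation}
The terms containing derivatives of $\chi$ obey the same bound.

The jump $A_r(R-)-A_r(R+)$ is bounded, by Lemma~\ref{decay} and elliptic estimates. Outside $Z$ it equals $(\Lambda_\infty g)(\theta/h)+o(1)$. This follows from $\kappa_0\to3/2$, Lemma~\ref{geom}(3), and the uniqueness of bounded solutions on $E_\infty$. By Lemma~\ref{flux}, the difference $Y=V-A$ therefore satisfies
$$-\cL Y=(e+p^1)\,\delta_S+b,$$
where $-C\leq e\leq CT^2$, and $e=o(1)$ outside $Z$. Also $p^1\geq0$, and
$$\|p^1\|_2\leq CN^{1/4}T^2(Th)^{1/2}+o(1)=o(1).$$
Lemma~\ref{apriori} shows that $Y=o(1)$ on $\{r=r_0\}$.

Let $V^1\geq0$ solve $-\cL V^1=p^1\delta_S$ on the shell $\{r_0<r<R+\delta\}$ with zero boundary values. This is possible because the width of the shell is less than $\pi/k$. Extended by zero, it satisfies $-\cL V^1\leq p^1\delta_S$ on $K^+$. Lemma~\ref{super} gives
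\begin{equation}\label{lower}
Y\geq V^1-CX\quad\text{on }K^+ .
\end{equation}

Let $Z'=\{\omega\in Z,\ 1\leq y\leq T\}$, and let $q\in Z'$. Within lateral distance $CT$ of $q$ there is an arc of $\Gamma\cap Z$ of length $h$. By Lemma~\ref{flux}, the integral of $p^1$ over the disc of lateral radius $CT$ about $\omega(q)$ is at least $cN^{1/4}h^2$. The points of $S$ over this disc lie within hyperbolic distance $C\log T$ of $q$. Harnack's inequality for the Green function of the shell, along geodesics in $\overline B_R$, gives
$$V^1(q)\geq N^{1/4}T^{-C}.$$
On the other hand, $X(q)\leq C\log T$. Since $T\leq C(\log N)^3$, \eqref{lower} shows that $Y>0$ on $Z'$.

Outside $Z'$, \eqref{berror} gives $-\cL Y\geq-o(1)\big(\delta_S+y^{-1}\mathbf 1_{\{r<R\}}\big)$. The maximum principle on $K^+\setminus Z'$ now yields $Y\geq-o(1)X$. Hence $V\geq\min g-o(1)$ on $S$.
\end{proof}

\section{Approximation by second eigenfunctions}
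We first prove a rigidity statement on the core. Its hypothesis bounds the energy of $v/\Psi$ for the drift Laplacian with measure $\Psi^2d\nu$. This measure is so large along the connected chain of ends that $v/\Psi$ must be nearly constant there.

We need a weighted Poincar\'e inequality. Let $U$ be the intersection of $K$ with a ball of fixed radius centered at a point of $K$. In the Klein model centered at that point, $U$ is convex, and the Euclidean distance $d$ to $\pa K$ is concave on $U$. The Poincar\'e inequality on the convex body
$$\{(x,x')\in U\times\R^2\mid|x'|<d(x)\},$$
applied to functions of $x$, gives
\begin{equation}\label{poincare}
\inf_{t\in\R}\int_U(w-t)^2d^2\leq C\int_U|\n w|^2d^2 .
\end{equation}
The constant depends only on the radius; see \cite{PW}. The same holds with any convex domain in place of $K$.

\begin{prop}\label{rigid}
Let $N$ be large. Let $v\not\equiv0$ be a solution on $K$ which vanishes on $\pa K$ and satisfies
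\begin{equation}\label{energy}
\int_{K\cap\{r>R+1\}}\Psi^2\Big|\n\frac v\Psi\Big|^2d\nu\leq I^2,\qquad I^2:=\int_{E\cap\{r<R+1\}}v^2\,d\nu .
\end{equation}
Then $v$ has no zero on $S$.
\end{prop}

\begin{proof}
Let $q=(r,\xi_j)$ with $r\geq r_j$. Apply Lemma~\ref{decay} to $P_j$ on the part of $E$ before the cross-section through $q$, and use \eqref{harnack}. We find that $p_j\leq CP_j(q)e^{-5(r-R)}$. Since $\int p_j=h^2$ and $m_j\geq che^{-\ell}$,
\begin{equation}\label{growth}
\frac{\Psi(q)}{\sinh r}\geq N^{-C}e^{-\ell}e^{4(r-R)}.
\end{equation}

Put $w=v/\Psi$, and let $B=B(q,L_3)$, where $L_3$ is a large constant. On $K\cap B(q,2L_3)$, the function $\Psi$ is comparable to $\Psi(q)\dist(\cdot,\pa K)$. By \eqref{poincare} and \eqref{energy}, there is $t\in\R$ such that the $L^2(d\vol)$ norm of $v-t\Psi$ on this set is at most $CI\sinh r$. Now $v-t\Psi$ is a solution which vanishes on $\pa K$. The boundary gradient estimate therefore gives $|v-t\Psi|\leq CI\sinh r\,\dist(\cdot,\pa K)$ on $K\cap B$. Hence
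$$\osc_{K\cap B}w\leq CI\,\frac{\sinh r}{\Psi(q)} .$$

The balls centered at $(r_j+i,\xi_j)$, for $i=0,1,2,\dots$, cover $E_j$, and each contains the center of the next. Because $\xi_j$ and $\xi_{j+1}$ are at distance comparable to $d_j$, the first ball for $E_j$ also contains $(r_{j+1},\xi_{j+1})$. Sum the oscillations, using \eqref{growth}, $r_j\geq R+\ell$ and $M\leq N^3e^\ell$. The total is at most $N^Ce^{-2\ell}I$. Since $\ell=R^2$, there is a constant $w_0$ such that
$$|w-w_0|\leq\eta:=e^{-\ell}I\quad\text{on }E_1\cup\dots\cup E_M.$$

Let $g=v|_S$. The functions $\pm(v-G_g-w_0\Psi)-\eta\Psi$ are solutions on $E$ which vanish on $\pa E$ and are bounded above. By Lemma~\ref{decay},
\begin{equation}\label{close}
|v-G_g-w_0\Psi|\leq\eta\Psi\quad\text{on }E.
\end{equation}
The flux of $v-G_g$ is $\Lambda g$, so $|\Lambda g-w_0p|\leq\eta p$. Lemma~\ref{apriori} gives
\begin{equation}\label{final}
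\|g-w_0\Lambda^{-1}p\|_\infty\leq N^C\eta .
\end{equation}

By \eqref{close} and \eqref{final}, $I\leq N^C(|w_0|+e^{-\ell}I)$, and hence $I\leq2N^C|w_0|$. Since $I>0$ by unique continuation, $w_0\neq0$. Dividing \eqref{final} by $w_0$, we find that $g/w_0=\Lambda^{-1}p+o(1)$ uniformly on $S$. Proposition~\ref{positive} completes the proof.
\end{proof}

From now on $N$ is fixed and large, and constants may depend on it. For $t\geq0$, the \emph{room} $D_t$ is the $\delta$-neighborhood of the convex hull of a closed ball of radius $t$ and one ideal point. It has one end, which is asymptotic to a $\delta$-tube. The bottom $\lambda_1(D_t)$ of its spectrum is nonincreasing in $t$, and
$$\lambda_1(D_0)>2,\qquad\lambda_1(D_R)\leq1+\frac{\pi^2}{R^2}<\lambda.$$
When $\lambda_1(D_t)<2$ it is an eigenvalue, because the end is thin. The function $\min(2,\lambda_1(D_t))$ is continuous, since by \eqref{mean} the eigenfunctions decay uniformly in the end. Fix $t_*\in(0,R)$ with $\lambda_1(D_{t_*})=\lambda$.

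Let $\mathcal P=\{s\in[0,1]^M\mid\sum s_j=1\}$. For $s\in\mathcal P$ and large $\sigma$, put
$$z_j=(\sigma,\xi_j),\qquad t_j=\frac{t_*s_j}{\max_is_i}.$$
Let $\Omega_{\sigma,s}$ be the $\delta$-neighborhood of the convex hull of $\overline B_R$ and the closed balls $\overline B(z_j,t_j)$. It is bounded and convex. Let $\lambda_{\sigma,s}$ be the first Dirichlet eigenvalue of the connected set $\Omega_{\sigma,s}\setminus\overline B_R$. Let $\Psi_{\sigma,s}$ be $\sinh r$ times its positive eigenfunction, normalized so that its flux has the same integral as $p$.

\begin{lemma}\label{rooms}
As $\sigma\to\infty$, both $\lambda_{\sigma,s}$ and $\lambda_2(\Omega_{\sigma,s})$ tend to $\lambda$, uniformly in $s$. For large $\sigma$,
\begin{equation}\label{order}
\lambda_2(\Omega_{\sigma,s})\leq\lambda_{\sigma,s}.
\end{equation}
Moreover, one can choose $s=s(\sigma)$ so that $\Psi_{\sigma,s(\sigma)}\to\Psi$ locally uniformly on $E$.
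\end{lemma}

\begin{proof}
Hyperbolic simplices are uniformly thin, so $\Omega_{\sigma,s}$ lies within a bounded distance of the union of the segments $[o,z_j]$. Convex hulls vary continuously in the Klein model. Consider a sequence with $\sigma\to\infty$ along which the $t_j$ converge. Seen from $o$, the domains converge to $K$. Seen from $z_j$, they converge to a room. Seen from a point of $[o,z_j]$ far from both endpoints, they converge to a $\delta$-tube.

By \eqref{mean}, normalized eigenfunctions with eigenvalue at most $2$ decay exponentially into these tubes. Thus they subconverge, without loss of $L^2$ norm, to eigenfunctions of the disjoint union of $K$ and the limiting rooms. The same holds with $\overline B_R$ removed and $E$ in place of $K$.

No room has spectrum below $\lambda$, and at least one is $D_{t_*}$. By \eqref{coercive}, $E$ has no spectrum below $\lambda$. Hence $\liminf\lambda_{\sigma,s}\geq\lambda$, and a test function in the largest room gives $\lambda_{\sigma,s}\to\lambda$. By Proposition~\ref{gap}, $K$ has just one eigenvalue below $\lambda$, so $\liminf\lambda_2(\Omega_{\sigma,s})\geq\lambda$. The sets $B_R$ and $\Omega_{\sigma,s}\setminus\overline B_R$ are disjoint, and $\lambda_1(B_R)<\lambda$. The min-max principle gives \eqref{order}, and with it the convergence of $\lambda_2$.

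Let $m=\sum m_j$. By the boundary Harnack inequality, any sequence $\Psi_{\sigma,s}$ with $\sigma\to\infty$ has a locally convergent subsequence. By Lemma~\ref{martin}, the limit is $m\sum_j\mu_jP_j$ for some $\mu\in\mathcal P$. Suppose that $s_j=0$ along the sequence. Then the $j$-th end of $\Omega_{\sigma,s}$ is thin all the way to $z_j$. By \eqref{mean}, the maximum of $\Psi_{\sigma,s}$ over this end is attained at bounded distance from $o$. The limit is therefore bounded on $E_j$, and $\mu_j=0$.

Choose $\zeta_i\in C_c(E)$ with $m\int\zeta_iP_j=\delta_{ij}$. Let $\mathcal F_\sigma(s)$ be the point of $\mathcal P$ nearest to $\big(\int\zeta_i\Psi_{\sigma,s}\big)_{i=1}^M$. For fixed large $\sigma$, the map $\mathcal F_\sigma:\mathcal P\to\mathcal P$ is continuous. Put $\mu^*_j=m_j/m>0$. By the previous paragraph, for large $\sigma$,
\begin{equation}\label{faces}
s_j=0\quad\Longrightarrow\quad\mathcal F_\sigma(s)_j<\mu_j^* .
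\end{equation}

Let $a_j(s)=(\mu_j^*-\mathcal F_\sigma(s)_j)_+$ and $|a|=\sum a_j$. By Brouwer's theorem, the map $s\mapsto(s+a(s))/(1+|a(s)|)$ has a fixed point $s(\sigma)$. There $a=|a|s$, so \eqref{faces} forces every $s_j$ to be positive. If $|a|>0$, then $\mathcal F_\sigma(s)_j<\mu_j^*$ for all $j$, which is impossible since both sides have sum $1$. Hence $a=0$, and $\mathcal F_\sigma(s(\sigma))=\mu^*$. Every limit of $\Psi_{\sigma,s(\sigma)}$ is thus $\sum m_jP_j=\Psi$.
\end{proof}

{\bf Proof of Theorem~\ref{thm1}.}
Write $\Omega_\sigma$, $\Psi_\sigma$ and $\lambda_\sigma$ for the objects with $s=s(\sigma)$. We claim that, for large $\sigma$, no second eigenfunction of $\Omega_\sigma$ has a zero on $S$. Otherwise there is a sequence $\sigma\to\infty$ of second eigenfunctions which do. Multiply them by $\sinh r$ to obtain functions $v_\sigma$, normalized in $L^2(\Omega_\sigma\cap B_{R+3},d\nu)$.

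Let $\chi=\min(1,(r-R)_+)$. Integrate by parts, using first the equation for $\Psi_\sigma$ and then that for $v_\sigma$. By \eqref{order},
\begin{align*}
\int\Psi_\sigma^2\Big|\n\frac{\chi v_\sigma}{\Psi_\sigma}\Big|^2d\nu
&=\int\Big(|\n(\chi v_\sigma)|^2-(\lambda_\sigma-1)\chi^2v_\sigma^2\Big)d\nu\\
&=\int|\n\chi|^2v_\sigma^2\,d\nu+\big(\lambda_2(\Omega_\sigma)-\lambda_\sigma\big)\int\chi^2v_\sigma^2\,d\nu\\
&\leq\int_{\{R<r<R+1\}}v_\sigma^2\,d\nu .
\end{align*}
On each bounded part of $\Omega_\sigma\cap\{r>R+1\}$, the function $\Psi_\sigma$ is comparable to the distance to $\pa\Omega_\sigma$, uniformly in $\sigma$. Applying \eqref{poincare} along chains of small balls starting in $\{R+1<r<R+3\}$, we see that $v_\sigma$ is bounded in $L^2$ on bounded sets. By elliptic estimates and Lemma~\ref{rooms}, a subsequence converges locally uniformly to a solution $v\not\equiv0$ on $K$ which vanishes on $\pa K$. It satisfies \eqref{energy} by Fatou's lemma, and it has a zero on $S$. This contradicts Proposition~\ref{rigid} and proves the claim.

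Fix a large $\sigma$, and let $\Omega=\Omega_\sigma$. If $\lambda_2(\Omega)$ were multiple, some second eigenfunction would vanish at a given point of $S$. Hence it is simple, and we may assume that $u_2>0$ on $S$. Since $\lambda_2(\Omega)>\lambda_1(B_R)$, the function $u_2$ is negative somewhere in $B_R$. By Courant's theorem, $\{u_2<0\}$ is connected, so it is contained in $B_R$. Thus $u_2\geq0$ on $\Omega\setminus B_R$, and the strong maximum principle gives $u_2>0$ there. Finally, $R\to\infty$ as $N\to\infty$.
\qed

\medskip

{\bf Proof of Corollary~\ref{cor1}.}
Let $\Omega$ be as in Theorem~\ref{thm1}, and let convex domains $\Omega_i$ converge to it in the Hausdorff distance. In the Klein model centered at $o$, they lie between dilates of $\Omega$ whose ratios tend to $1$. Hence their eigenvalues converge. Since $\lambda_2(\Omega)$ is simple, so is $\lambda_2(\Omega_i)$ for large $i$, and the normalized second eigenfunctions, with suitable signs, converge uniformly on $\overline B_R$. They are therefore positive on $S$ and negative somewhere in $B_R$. As above, Courant's theorem confines their nodal sets to $B_R$. Polyhedra and smooth strictly convex bodies are dense among convex bodies, as one sees in the Klein model.
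\qed

\end{document}
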